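\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\Tb}{\overline{\mathcal T}}
\newcommand{\RO}{\mathcal R}
\newcommand{\Pp}{\mathsf P^+}
\newcommand{\Sg}{\Sigma}
\newcommand{\vare}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Lam}{Lam}
\DeclareMathOperator{\Eul}{Eul}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\mean}{mean}
\renewcommand{\Im}{\operatorname{Im}}

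\begin{document}

\title{Real opers of higher rank: degenerations, hives, and Fock--Goncharov laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the opers of arbitrary rank $N$ on a punctured Riemann surface that have real holonomy and vanishing exponents at the punctures. They correspond bijectively to reduced integral laminations in the sense of Fock and Goncharov, that is, to systems of Knutson--Tao hives on a triangulation. The correspondence is invariant under deformation and commutes with the mapping class group. For $N=3$ the labels are non-elliptic webs. This is a higher rank version of the classification of real projective structures by multicurves. We deduce it from a classification of real opers on bordered surfaces, where the lamination is read from the local exponents that appear when arcs are pinched. The main analytic tool is an area identity, which gives bounds that are uniform over all real opers.
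\end{abstract}

\section{Introduction}

\subsection{Main results}

Fix $N\ge2$. Let $X$ be a compact Riemann surface with at least one point removed, of negative Euler characteristic. An \emph{oper} of rank $N$ on $X$ is a holomorphic differential operator
\[L=\partial^N+q_2\partial^{N-2}+\dots+q_N\]
acting on $\frac{1-N}2$-differentials. A basis of solutions gives a developing map to $\C\PP^{N-1}$ with holonomy in $\PGL(N,\C)$. At a puncture $x=0$ we require the coefficients of $L$ in the coordinate $\log x$ to be $O(x)$, so that the local monodromy is unipotent with one Jordan block. The oper is \emph{real} if its holonomy is conjugate into $\PGL(N,\R)$. We write $\RO(X)$ for the set of real opers.

For $N=2$ an oper is a projective structure, and a real one has an evident topological invariant: the curves that develop into $\R\PP^1$. For $N\ge3$ the subspace $\R\PP^{N-1}$ has codimension at least two, and this invariant is lost. We show that it is replaced by a higher lamination. Such a lamination consists of a hive on each triangle of an ideal triangulation, and a change of triangulation acts by the octahedron recurrence. It is \emph{reduced} if no peripheral part can be removed from it. The definitions are in Section~\ref{sub:hives}. Let $\Lam_0(X)$ be the set of reduced laminations.

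\begin{thm}\label{thm:main}
For every $N\ge2$ there is a bijection $\RO(X)\to\Lam_0(X)$. The lamination of a real oper stays constant when the surface and the oper are deformed, and the bijection commutes with the mapping class group. Thus the space of real opers over the Teichm\"uller space $\T(X)$ is equivariantly homeomorphic to $\T(X)\times\Lam_0(X)$.
\end{thm}

For $N=2$ the reduced laminations are the multicurves without peripheral loops. For $N=3$ they are, by \cite{DS}, the non-elliptic webs without peripheral loops. In every rank the theorem determines the monodromy of the accessory parameters: a loop in moduli space returns a real oper to itself exactly when its mapping class fixes the lamination.

To find the lamination we open the punctures into holes. On a surface $\Sg$ with boundary, an oper is called real if the whole boundary develops into one copy of $\R\PP^{N-1}$. Ramification is allowed at marked boundary points. Let $\Lam(\Sg)$ be the set of all laminations, reduced or not. A lamination assigns a dominant weight $\gamma_a$ of $\SL_N$ to each oriented arc $a$, which plays the role of an intersection number. Let $\rho$ be the Weyl vector.

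\begin{thm}\label{thm:bordered}
For every stable bordered surface $\Sg$ there is a bijection $\RO(\Sg)\to\Lam(\Sg)$ which is invariant under deformation and commutes with the mapping class group. If an arc $a$ is pinched, the real oper with a given lamination converges, and its exponents at the resulting node are $\gamma_a+\rho$.
\end{thm}

When $\Sg$ has no marked points and all its holes shrink to punctures, each real oper converges as well. The label of the limit in Theorem~\ref{thm:main} is the reduced part of the lamination.

In Section~\ref{sec:area} we prove the area identity (Lemma~\ref{lem:area}). It holds with a constant that depends only on $N$, and all our a priori estimates come from it. Section~\ref{sec:local} describes the real opers near a degenerate surface. The main result of Section~\ref{sec:sheets} is Theorem~\ref{thm:sheets}, which states that no real oper escapes to infinity when arcs are pinched or holes are shrunk. Section~\ref{sec:hives} identifies the change of triangulation with the octahedron recurrence and proves Theorem~\ref{thm:bordered}. In Section~\ref{sec:punctures} we show that shrinking a hole forgets exactly the peripheral part of the lamination, which gives Theorem~\ref{thm:main}.

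\subsection{Comments and discussions}

Real opers form the spectral side of the analytic Langlands correspondence of Etingof, Frenkel and Kazhdan \cite{EFK1,EFK2}; see \cite{AT} for rank two on the punctured sphere and \cite{EFK3} for real curves. In rank two and on closed surfaces, they are classified by multicurves through the work of Goldman \cite{Gol87}, Tanigawa \cite{Tan} and Scannell--Wolf \cite{SW}. It is noted in \cite{EFK1} that no similar description was known for other non-abelian groups. Gaiotto and Teschner \cite{GT} conjectured a topological classification in rank two with general punctures, and proposed that all real opers are created by line operators. Bonk, Junnila, Rohde and Wang \cite{BJRW} proved the classification when the real locus is a smooth Jordan curve through the punctures. Their paper was our starting point.

In higher rank, the strongest result we know is the recent theorem of Dimakis and Wentworth \cite{DW} that real opers on a closed surface are transverse intersection points, and hence discrete. For $N=2$ this is due to Faltings \cite{Fal}, and according to \cite{DW} discreteness was also announced by Etingof, Frenkel and Kazhdan. The positivity in \eqref{eq:rankone} below is the one used in \cite{DW}, and the function $\chi$ appearing there is the Hecke eigenvalue of \cite{EFK2}. The idea of estimating all the operators $L_j$ of Section~\ref{sec:area} together comes from H\"ormander's inequality \cite{Hor}.

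For a disc, real opers are the solutions of real osculating Schubert problems. In rank two they are classified by the nets of Eremenko and Gabrielov \cite{EG}, which are the geodesic multichords of Peltola and Wang \cite{PW}. In any rank they are counted by the theorem of Mukhin, Tarasov and Varchenko \cite{MTV}, which we use. Labelling them by collisions of points goes back to Purbhoo \cite{Pur} and Speyer \cite{Spe}, and the corresponding combinatorics of hives is due to Henriques--Kamnitzer \cite{HK} and Akhmejanov \cite{Akh}. We claim no novelty for the disc case, but we include short proofs in the form we need.

We do not treat closed surfaces, nonzero exponents at the punctures, or groups of other types. In particular, the punctures considered in \cite{BJRW}, and the conjecture of \cite{GT} for general exponents, lie outside Theorem~\ref{thm:main}.

\section{Preliminaries}

A \emph{dominant weight} is a vector $\lambda_1\ge\dots\ge\lambda_N$ with sum zero and integer differences. We write $\Pp$ for the set of dominant weights, and put
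\[\rho=\big(\tfrac{N-1}2,\dots,\tfrac{1-N}2\big),\qquad \lambda^*=(-\lambda_N,\dots,-\lambda_1),\qquad |\lambda|_k=\lambda_1+\dots+\lambda_k .\]
The weights of the standard representation are $\vare_1,\dots,\vare_N$, and $\square=\vare_1$. We set $\kappa=N^2-1$.

\subsection{Bordered surfaces and their degenerations}

A \emph{bordered surface} $\Sg$ is a compact connected Riemann surface with nonempty boundary and $n\ge0$ marked boundary points. We always assume that it is \emph{stable}, meaning $2\Eul(\Sg)<n$. The marked points cut the boundary into \emph{segments}. A boundary circle without marked points is a \emph{hole}, and it also counts as a segment.

We let $\Sg$ degenerate in two ways. Disjoint simple arcs with ends on the segments may be pinched to \emph{nodes}, and holes not met by these arcs may shrink to \emph{punctures}. A node counts as a marked point on each of its two sides. Each component of the result must be stable, where $\Eul$ is computed with the punctures removed. Adding these surfaces to the Teichm\"uller space $\T=\T(\Sg)$ gives a manifold with corners $\Tb$. Its strata are products of Teichm\"uller spaces, and hence cells.

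Over $\Tb$ the doubles of the surfaces form a family of stable curves. Local coordinates on $\Tb$ are given by the moduli of the components and one plumbing parameter $t\ge0$ for each node or puncture. The corresponding neck of the double is $\{xy=t\}$. The involution is $(x,y)\mapsto(\bar x,\bar y)$ for an arc and $(x,y)\mapsto(\bar y,\bar x)$ for a hole. At a marked point we take a real coordinate $x$ and put $y=0$. In all three cases we work in the \emph{logarithmic chart} $\log x$, with derivation $\theta=x\partial_x-y\partial_y$. A marked point then becomes an end of $\Sg$ shaped like a strip.

\subsection{Real opers}

On the doubles we consider opers that are invariant under the involution and whose coefficients in the logarithmic charts are holomorphic in $(x,y)$. The \emph{exponents} at a node, puncture or marked point are the roots of $w^N+\sum q_k(0,0)w^{N-k}$. They change sign when seen from the other side of a node.

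Let $\omega$ be the dualizing sheaf of the double, twisted by the marked points. The difference of two opers is an operator $D=\sum_{k\ge2}d_k\partial^{N-k}$, and its leading coefficient is a section of some $\omega^k$. Since $H^1(\omega^k)=0$ for $k\ge2$, our opers form a real analytic affine bundle over $\Tb$, of real rank
\begin{equation}\label{eq:rank}
-\kappa\Eul(\Sg)+n\big(\tfrac{N(N+1)}2-1\big).
\end{equation}
Locally on $\Tb$ we write $L=L^0+\sum c_mD_m$, where $D_m$ has order $N-k(m)$ and the leading coefficients of the $D_m$ form bases of the real sections of the $\omega^k$. The \emph{size} of $L$ is
\[\Lambda=\max\big(1,\max_m|c_m|^{1/k(m)}\big).\]
Then $|q_k|\le C\Lambda^k$ in a fixed atlas that includes the logarithmic charts. Conversely, induction on $k$ shows that for $D=\sum c'_mD_m$,
\begin{equation}\label{eq:triangular}
|d_k|\le\eta\Lambda^{k-1}\ \text{ on a fixed disc in each component, for all }k
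\quad\Longrightarrow\quad |c'_m|\le C\eta\Lambda^{k(m)-1}.
\end{equation}

A \emph{real form} is the image of $\R\PP^{N-1}$ under an element of $\PGL(N,\C)$.

\begin{df}
An oper on a surface in $\Tb$ is \emph{real} if the following conditions hold.
\begin{enumerate}[label=(\roman*),nosep]
\item On each component there is a real form that is preserved by the holonomy and contains the developing image of every segment.
\item At each marked point, and on each side of a node, the projective monodromy is trivial and the exponents are $\lambda+\rho$ for some $\lambda\in\Pp$. We call $\lambda$ the \emph{weight} of the point.
\item At each puncture all exponents vanish.
\end{enumerate}
\end{df}

The two sides of a node have dual weights. If every boundary circle has shrunk to a puncture, we recover the set $\RO(X)$ of the introduction. On a component with boundary, one segment determines the real form, and the developing map extends to the double by reflection in it. At a marked point the solutions carry a flag, given by their order of vanishing.

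\begin{lem}\label{lem:rigid}
Consider one component of a surface in $\Tb$.
\begin{enumerate}[label=(\roman*),nosep]
\item For a real oper, a traceless endomorphism of the solution space that commutes with the holonomy and preserves the flags at the marked points is zero.
\item Suppose that the component has no boundary and that $L$ has vanishing exponents. Then its holonomy preserves at most one real form. If representations preserving real forms $\sigma_j$ converge to this holonomy, then the $\sigma_j$ converge to a real form that it preserves.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The endomorphism acts on the bundle of $(N-1)$-jets over the double. The hypotheses make this action holomorphic in the logarithmic charts. The jet bundle is filtered by order of vanishing, and an endomorphism that does not preserve this filtration yields a nonzero section of a negative power of $\omega$. So the filtration is preserved at every point. Every solution vanishing to order $N-1$ somewhere is then an eigenvector, and the endomorphism is scalar.

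(ii) The holonomy is irreducible. Indeed, the Wronskian of an invariant subspace of dimension $0<m<N$ is a twisted section of $\omega^{-m(N-m)/2}$. A power of it would be a nonzero holomorphic section of a line bundle of negative degree.

Lift the representations to $\SL_N$. A real form is given by an antilinear involution that commutes with the representation up to a character, and only finitely many characters can occur. After rescaling, any subsequence of these involutions has a nonzero limit point. Its kernel is invariant, so it is invertible and defines a real form. The product of two involutions for $L$ commutes projectively, and hence exactly, with a unipotent Jordan block. It therefore has nonzero trace. This forces its character to be trivial, so it is scalar by Schur's lemma.
\end{proof}

\subsection{Hives and laminations}\label{sub:hives}

A \emph{triangulation} of $\Sg$ is a system of arcs whose pinching leaves only discs with three marked points. We draw the segments as vertices, the marked points as boundary sides and the arcs as edges. Any two triangulations are joined by flips \cite{Hat}.

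On a triangle with vertices $1,2,3$, consider the lattice points $ie_1+je_2+ke_3$ with $i,j,k\ge0$ and $i+j+k=N$. A \emph{hive} is a real function $f$ on these points that vanishes at the corners and satisfies the following condition. For every unit rhombus, the sum of $f$ at the obtuse vertices minus the sum at the acute vertices is a nonnegative integer. The side from $i$ to $j$ then carries a dominant weight $\gamma_{ij}=\gamma_{ji}^*$, defined by
\[f\big((N-k)e_i+ke_j\big)=|\gamma_{ij}|_k .\]
By \cite{KT}, the number of hives with given sides is $\dim(V_{\gamma_{12}}\otimes V_{\gamma_{23}}\otimes V_{\gamma_{31}})^{\SL_N}$.

A \emph{lamination} is a choice of hives on the triangles that agree along the edges. To flip the diagonal of a quadrilateral $1234$, one extends $f$ to the lattice tetrahedron by the octahedron recurrence
\begin{equation}\label{eq:oct}
f_{13}+f_{24}=\max(f_{12}+f_{34},\,f_{14}+f_{23}),\qquad f_{ij}=f(v+e_i+e_j),
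\end{equation}
where $v\in\Z_{\ge0}^4$ has sum $N-2$. Flips take laminations to laminations bijectively \cite{KTW}, and the resulting set $\Lam(\Sg)$ does not depend on the triangulation. It is the set of positive integral tropical points of Fock--Goncharov \cite{FG} and Goncharov--Shen \cite{GS}.

Let $p$ be a hole and $\mu$ an integral weight. The \emph{shift} by $\mu$ at $p$ adds, for each corner at $p$, the number $|\mu|_i$ at the lattice points whose coordinate towards that corner is $i$. Shifts commute with \eqref{eq:oct}. The shift adds $\mu_i-\mu_{i+1}$ to each rhombus that points towards $p$ and has its short diagonal at level $i$, and it leaves all other rhombi unchanged. Call a lamination \emph{reduced} if it is not obtained from another lamination by a nonzero dominant shift. Taking minima over rhombi shows that each class of laminations modulo shifts contains exactly one reduced lamination.

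\section{The area identity}\label{sec:area}

This section contains the estimates on which the rest of the paper depends. Their constants do not depend on the oper.

Let $L$ be a real oper on one component. Choose a row vector $\psi$ of solutions, with Wronskian of modulus one, for which the real form is $\R\PP^{N-1}$. Along each segment, in a real coordinate, $\psi$ is real up to a constant factor. Let $\phi$ be the column vector with $\psi^{(j)}\phi=\delta_{j,N-1}$ for $0\le j\le N-1$. Its entries solve the transposed equation $L^t\phi=0$. We put
\[\chi=\psi\,\bar\phi .\]
This function is well defined up to constant factors of modulus one. For a holomorphic operator $D$ with the same source and target as $L$, let $A_D=\phi\,(D\psi)$. This matrix has rank at most one, and
\begin{equation}\label{eq:rankone}
\tr(A_D\overline{A_{D'}})=D\chi\;\overline{D'\chi}.
\end{equation}
The integral of \eqref{eq:rankone} against area does not depend on coordinates, and we denote it by $\langle D\chi,D'\chi\rangle$. If $D$ has order less than $N$ and $D\chi=0$, then $D\psi=0$ because the entries of $\phi$ are linearly independent. Hence $D=0$.

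For a function $u$, let $Ju$ be the column vector with $u^{(j)}=\psi^{(j)}Ju$ for $j\le N-1$. Variation of parameters gives $(Ju)'=\phi\,Lu$. We apply $J$ to row vectors entry by entry. Finally, define operators $L_j$ by
\[L(fu)=\sum_{j=0}^Nf^{(j)}L_ju .\]
If $L=P(\partial)$ has constant coefficients, then $L_j=P^{(j)}(\partial)/j!$. In general $L_N=1$.

\begin{lem}\label{lem:stokes}
Consider a deformation of $\Sg$ inside a fixed Riemann surface, in which the marked points and punctures stay fixed and the boundary moves with inward normal velocity $u$. Let $\dot L$ be the derivative of a family of opers that is real, at least to first order, and has constant exponents. If $D=\sum_{k\ge2}d_k\partial^{N-k}$ is holomorphic and its coefficients in the logarithmic charts vanish at the marked points and punctures, then
\[\langle D\chi,\dot L\chi\rangle=-\oint_{\partial\Sg}u\,d_2\,\dd z .\]
\end{lem}

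\begin{proof}
Choose $\psi$ along the family as above, and put $B=J\dot\psi$. Then $B'=-A_{\dot L}$. The variation of the holonomy is real, so $\Im B$ is equivariant under conjugation by the holonomy. Differentiating the boundary condition gives $\Im\dot\psi=-u\cdot\psi$ on the boundary, where $u\cdot\psi=u\psi'+\frac{1-N}2u'\psi$. By \eqref{eq:rankone} and Stokes' theorem,
\[\langle D\chi,\dot L\chi\rangle=-\int\bar\partial\tr\big(A_D(\bar B-B)\big)=\oint\tr(A_D\Im B)\,\dd z=-\oint D(u\cdot\psi)\,\phi\,\dd z .\]
The last integrand equals $u\,d_2$. The ends contribute nothing: in the frame given by jets, $A_D=O(|x|)$, while $\Im B$ grows at most like a power of $\log(1/|x|)$.
\end{proof}

For the rest of this section $\Sg$ has no punctures. Let $\widetilde\Sg$ be its universal cover.

\begin{lem}[Area identity]\label{lem:area}
Let $\zeta$ be a conformal map from the interior of $\widetilde\Sg$ onto the unit disc, and let $f=\zeta^m$ with $m\ge1$. Then
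\[\int_{\widetilde\Sg}\Big|\sum_{j=1}^Nf^{(j)}L_j\chi\Big|^2=N\int_{\widetilde\Sg}|f'|^2=N\pi m .\]
\end{lem}

\begin{proof}
The matrix $F=J(f\psi)$ represents multiplication by $f$ on $(N-1)$-jets at $z$. So $F=fI+Z$, where $Z$ is strictly triangular for the flag given by the order of vanishing at $z$. Also $F'=\phi\,L(f\psi)$ has its image in the smallest member of this flag, so $Z'$ preserves the flag. By \eqref{eq:rankone},
\[|L(f\chi)|^2=\tr(F'\overline{F'})=N|f'|^2+\bar\partial\tr(Z'\bar Z).\]
On the boundary the flag is real, and therefore $\tr(Z'\bar Z)=0$ there.

It remains to justify Stokes' theorem on $\widetilde\Sg$. Use a complete metric on the double that is cylindrical near the marked points. Every point of $\Sg$ is within bounded distance of the boundary, so the real structure is bounded in the frame given by jets. Hence $|\tr(Z'\bar Z)|\le C\sum_{j=1}^N|f^{(j)}|^2$, where $C$ may depend on $L$. By reflection, $\zeta$ extends univalently to the double of $\widetilde\Sg$, and it is bounded outside a compact set. Cauchy's estimates then show that the $f^{(j)}$ are square integrable on $\widetilde\Sg$. An exhaustion by cutoff functions with bounded gradient finishes the proof.
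\end{proof}

\begin{cor}\label{cor:local}
Let $B$ be a coordinate disc of radius $r$ in the interior of $\widetilde\Sg$, and suppose that the hyperbolic density at its center $z_0$ is at least $c/r$. Then
\begin{equation}\label{eq:Lj}
\mean_{B/2}|L_j\chi|^2\le Cr^{2j-2},\qquad 1\le j\le N .
\end{equation}
Suppose in addition that $|q_k|\le R^k$ on $B$, with $R\ge1/r$. Then for $m\le N$, and for every holomorphic operator $D=\sum_{k\ge2}d_k\partial^{N-k}$,
\begin{align}
\mean_{B/4}|\nabla^mL_j\chi|^2&\le CR^{2m}r^{2j-2},\label{eq:elliptic}\\
|d_k(z_0)|&\le CR^{k-1}\big(\mean_B|D\chi|^2\big)^{1/2}.\label{eq:coeff}
\end{align}
The constant $C$ depends only on $N$ and $c$.
\end{cor}

\begin{proof}
We may take $r=1$ and $\zeta(z_0)=0$. By Koebe's distortion theorem, $|\zeta'|$ is bounded below on $B/2$. The matrix $((\zeta^m)^{(j)})_{1\le m,j\le N}$ is bounded there, and its determinant is a nonzero constant times $(\zeta')^{N(N+1)/2}$. So Lemma~\ref{lem:area} gives \eqref{eq:Lj}.

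The function $L_j\chi$ is annihilated by the elliptic operator $\overline{L^t}$. Interior estimates on discs of radius comparable to $1/R$ give \eqref{eq:elliptic}.

For the last claim, let $Z_0$ be the matrix $Z$ above for $f=z$. Then $F=\sum_jf^{(j)}Z_0^j/j!$. Comparing this with $F'=\sum_jf^{(j)}\phi L_j\psi$ gives $\phi L_j\psi=Z_0^{j-1}/(j-1)!+(Z_0^j)'/j!$. Telescoping, we get
\[\sum_{j=1}^N(-\partial)^{j-1}(\phi\,L_j\psi)=I .\]
Inserting the complex conjugate of this identity between $D\psi$ and $\phi^{(m)}$ yields
\[(D\psi)\,\phi^{(m)}=\sum_{j=1}^N(-\bar\partial)^{j-1}\Big(D\chi\;\overline{\bar\partial^mL_j\chi}\Big).\]
The left side is holomorphic. Integrating against a radial bump function and using \eqref{eq:elliptic}, we bound its value at $z_0$ by $CR^m\|D\chi\|_{L^2(B)}$. That value equals $(-1)^md_{m+1}+\sum_{k\le m}O(R^{m+1-k})d_k$, so \eqref{eq:coeff} follows by induction.
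\end{proof}

\begin{cor}\label{cor:roots}
Let $z$ be a real coordinate at a boundary point, defined on the disc $|z|<r$ in the double of $\widetilde\Sg$. Let $P$ be a real monic polynomial of degree $N$ whose roots $\ell_j$ satisfy $|\ell_j|\le R$, with $R\ge1/r$. Suppose that on this disc the coefficient of $\partial^{N-k}$ in $L-P(\partial)$ is at most $\epsilon R^k$ for each $k$, with $\epsilon\le1/2$. Then
\[|\Im\ell_j|\le C\Big(\frac1r+\frac R{\log(1/\epsilon)}\Big).\]
\end{cor}

\begin{proof}
Here $L_1\chi(z)=(L_1\psi)(z)\phi(\bar z)$. For the operator $P(\partial)$ this expression equals $S(\Im z)$, where $S(s)=\sum_je^{2i\ell_js}$. By Gronwall's inequality, the two differ by at most $C\epsilon e^{CR|z|}$.

Let $\eta$ be a small multiple of $\min(r,R^{-1}\log(1/\epsilon))$. By reflection and Koebe's theorem, the hyperbolic density near $0$ is at least $c/\Im z$. So \eqref{eq:Lj} bounds the mean of $|S|^2$ over $[\eta,2N\eta]$. Hence there is $s\in[\eta,2\eta]$ such that $S(s),S(2s),\dots,S(Ns)$ are all bounded. Newton's identities give $|e^{2i\ell_js}|\le C$. The roots are symmetric under conjugation, and the claim follows.
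\end{proof}

\section{Real opers near a degenerate surface}\label{sec:local}

In this section we fix $\Sg_0\in\Tb$ and a real oper $L_0$ on it, and describe all nearby real opers. Opening a node involves no choice. Opening a puncture involves the choice of a dominant weight.

\begin{prop}\label{prop:local}
There is a neighborhood $\mathcal U$ of $(\Sg_0,L_0)$ with the following properties.
\begin{enumerate}[label=(\roman*),nosep]
\item A real oper in $\mathcal U$ has a locally constant \emph{index} $\mu_p\in\Pp$ at each puncture $p$ of $\Sg_0$ that has been opened.
\item Fix weights $(\mu_p)$. Every surface close enough to $\Sg_0$ carries exactly one real oper in $\mathcal U$ with these indices at its opened punctures. This oper depends continuously on the surface, and analytically on smooth surfaces.
\item In this family, the eigenvalues $e^{2\pi\ell_j}$ of the holonomy around $p$ satisfy $T\ell\to\pi(\mu_p+\rho)$ as $t_p=e^{-2T}\to0$.
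\end{enumerate}
\end{prop}

We begin with a Poincar\'e--Dulac normal form. In a logarithmic chart, write the oper as a companion system $\theta Y=A(x,y)Y$, and let $A_*$ be the value of $A(0,0)$ for $L_0$. Call a term $x^ay^bE$ \emph{resonant} if $E$ lies in the generalized eigenspace of $\ad A_*$ with eigenvalue $a-b$. We look for a gauge transformation $1+G$, with $G$ nonresonant, that takes $A$ to $A_*+K$ with $K$ resonant. The equation is
\[(\theta-\ad A_*)G+K=(A-A_*)(1+G)-GK .\]
The eigenvalues of $\ad A_*$ are integers, so the left side has a bounded inverse on absolutely convergent power series. On a small bidisc the contraction principle gives a unique small solution. It is analytic in all parameters and respects the involution.

At a node or marked point, diagonalize $A_*$ with eigenvalues $e_1>\dots>e_N$. Then
\[K_{ij}=r_{ij}\,x^{e_i-e_j}\quad(i\le j),\qquad K_{ij}=r_{ij}\,y^{e_j-e_i}\quad(i>j),\]
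where the $r_{ij}$ are real analytic functions of the parameters and $\tr K=0$. At a marked point only $i\le j$ occurs. Up to real matrices and scalars, the transport along a half circle is $e^{\pm\pi iK}$. So the segments on the two sides determine the same real form exactly when $K=0$, and this is also the condition for scalar monodromy.

At a puncture, use the coordinate $z$ given by $x=e^{-T-iz}$, in which the opened hole is $\Im z=0$. The normal form is $\partial_zY=A_pY$, where the constant real matrix $A_p$ is close to a nilpotent Jordan block. Let $P_p$ be its characteristic polynomial. The holonomy is $e^{2\pi A_p}$. An antilinear involution that commutes with it projectively commutes with $A_p$, and $A_p$ is cyclic. Hence, in this frame, the real forms preserved by the holonomy are
\begin{equation}\label{eq:forms}
e^{i\beta(A_p)}\,\R\PP^{N-1},\qquad \beta\text{ a real polynomial},\quad \deg\beta<N,\quad\tr\beta(A_p)=0 .
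\end{equation}

Now take as unknowns an oper $L$ on a surface near $\Sg_0$ and, for each component of $\Sg_0$, a real form $\sigma$ at a base point. Real forms make up a manifold of dimension $\kappa$. Choose standard generators of the fundamental group of each component, and impose the following equations.
\begin{enumerate}[label=(\alph*),nosep]
\item Each handle generator preserves $\sigma$ ($\kappa$ equations).
\item For each boundary circle of the component, $\sigma$ is the real form of one chosen segment of it ($\kappa$ equations).
\item All $r_{ij}$ vanish ($\kappa$ equations for a node, $\frac{N(N+1)}2-1$ for a marked point).
\item At each puncture, $\sigma$ has the form \eqref{eq:forms} ($\kappa-N+1$ equations).
\item At each puncture, $P_p$ is a prescribed polynomial close to $w^N$ ($N-1$ equations).
\end{enumerate}

\begin{lem}\label{lem:ift}
For all surfaces close to $\Sg_0$ and all prescribed $P_p$ close to $w^N$, the system (a)--(e) has exactly one solution near $L_0$ and its real forms. The solution is analytic in the parameters.
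\end{lem}

\begin{proof}
Suppose that the components have genera $g_C$, with $b_C$ boundary circles and $s_C$ punctures, and that there are $\nu$ nodes. Then $-\Eul(\Sg)=\nu+\sum_C(2g_C+b_C+s_C-2)$. By \eqref{eq:rank}, the equations outnumber the unknowns by $\kappa$ for each component.

We show that this many equations are redundant. In a frame where $\sigma$ is standard, each generator is a product of real matrices and matrices $e^{\pm i\xi}$, where the entries of the $\xi$ are linear in the functions that are set to zero in (a)--(d). The product of the commutators and boundary generators is trivial, and in particular real. This gives $\kappa$ linear relations among these functions, with analytic coefficients.

At the base point, the coefficients define a linear map to $\mathfrak{sl}(N,\R)$. We restrict it to (a), (b), (d), and those off-diagonal $r_{ij}$ that belong to the side of the given component. An element orthogonal to the image commutes with all the generators, by the usual computation of the differential of the surface relation \cite{Gol84}. It is also orthogonal to the nilradical of the flag at each marked point, so it preserves these flags. By Lemma~\ref{lem:rigid} it is zero, and the map is onto. The functions used here do not enter the relations of the other components at the base point. We may therefore discard $\kappa$ equations per component, each of which is an analytic linear combination of the remaining ones.

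It remains to show that the linearized system is injective. An element of its kernel is a first order real deformation $\dot L$ on $\Sg_0$ with constant exponents. Lemma~\ref{lem:stokes}, with $u=0$ and $D=\dot L$, gives $\dot L=0$. The variation of $\sigma$ then vanishes by (b) if the component has boundary, and by Lemma~\ref{lem:rigid} otherwise. The implicit function theorem applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
A real oper near $L_0$ satisfies (a)--(d), with real forms close to those of $L_0$ by Lemma~\ref{lem:rigid}. Conversely, a solution of (a)--(d) is real if and only if two further conditions hold. Each unopened puncture must have $P_p=w^N$, and at each opened puncture $\sigma$ must be the real form of the new hole.

Evaluate \eqref{eq:forms} at a fixed small point $x_0>0$, which corresponds to $z=iT'$ with $T'=T+\log x_0$. By Lemma~\ref{lem:ift}, $\beta$ depends analytically on the surface and on the polynomials $P_p$. The real form of the hole, transported to $x_0$, is $e^{iT'A_p}\R\PP^{N-1}$. So the condition is that $e^{2ig(A_p)}$ be scalar, where $g(w)=T'w-\beta(w)$.

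For large $T$, the polynomial $g$ is univalent on a fixed disc containing the roots $\ell_j$ of $P_p$. The condition therefore says that these roots are simple and that the numbers $g(\ell_j)/\pi$ differ by integers. These numbers have sum zero. So the roots are real, and in decreasing order they satisfy
\[\ell_j=\frac{\pi(\mu_p+\rho)_j+\beta(\ell_j)}{T'}\]
for a unique $\mu_p\in\Pp$. This defines the index. For fixed $(\mu_p)$ and large $T$, these equations are a contraction in the roots of all the $P_p$, where we read $1/T'=0$ at an unopened puncture. This proves (i) and (ii). Part (iii) follows because $\beta(0)=0$ when $A_p$ is nilpotent.
\end{proof}

\section{Real opers under degeneration}\label{sec:sheets}

A \emph{sheet} is a continuous choice of a real oper on every surface in $\Tb$. By Proposition~\ref{prop:local}, a sheet has a well-defined index at each puncture of each of these surfaces. The goal of this section is the following result.

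\begin{thm}\label{thm:sheets}
Let $\Sg'\in\Tb$ have $s$ punctures. Taking the value and the indices at $\Sg'$ gives a bijection from the set of sheets to $\RO(\Sg')\times(\Pp)^s$.
\end{thm}

The proof requires a bound on the size $\Lambda$ along three kinds of paths.

\subsection{Paths of smooth surfaces}

\begin{lem}\label{lem:paths}
Every real oper on a surface in $\T$ extends to a unique continuous family of real opers over $\T$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:local}, real opers form a local homeomorphism over the cell $\T$. So it suffices to lift analytic paths. A limit of real opers on smooth surfaces is real, so it suffices to bound $\Lambda$.

A small neighborhood of $\Sg$ in its double is an open Riemann surface, and hence Stein. Locally along the path we can therefore trivialize the family near $\Sg$, keeping the marked points fixed. The boundary then moves with a velocity $u$ that is bounded in our charts. We have $\dot L=\sum\dot c_mD_m+E$, where the $k$-th coefficient of $E$ is $O(\Lambda^k)$. By \eqref{eq:coeff} and \eqref{eq:triangular},
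\[|\dot c_m|\le C\Lambda^{k(m)-1}\big(\|\dot L\chi\|+\Lambda\big).\]
In particular $|\dot q_2|\le C\Lambda(\|\dot L\chi\|+\Lambda)$ on a neighborhood of $\Sg$. In addition, $\dot q_2$ vanishes at the marked points. Lemma~\ref{lem:stokes} gives $\|\dot L\chi\|^2\le C\Lambda(\|\dot L\chi\|+\Lambda)$. Hence $\|\dot L\chi\|\le C\Lambda$, and so $|\dot\Lambda|\le C\Lambda$.
\end{proof}

We call the families in this lemma \emph{open sheets}. In the next two subsections, constants may depend on the open sheet, and $T$ is large. For a function on a neck, $\langle q\rangle$ denotes its mean over a circle around the neck.

\subsection{Pinching the arcs of a triangulation}

Suppose that $\Sg$ has no marked points, and fix a triangulation. For each edge of the dual trivalent graph take a rectangle $[0,T]\times[0,\pi]$. Glue the halves of their short sides according to the graph, to obtain a ribbon surface $\Sg_T$. The doubles form a plumbing family with $t_a=e^{-T}$ for all arcs $a$. It converges to a union $\Sg_\infty$ of triangles.

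\begin{lem}\label{lem:pinch}
Along a sequence $T\to\infty$, every open sheet converges to a real oper on $\Sg_\infty$.
\end{lem}

\begin{proof}
We use the flat coordinate of the rectangles. Put $h_a=-\langle q_2\rangle$ on the neck $a$, and
\[H(T)=-\frac1T\oint_{\partial\Sg_T}q_2\,\dd z=2\sum_ah_a+O(\Lambda^2/T).\]

\emph{Step 1: $|H'|\le C\Lambda^2/T$.} Up to rescaling, increasing $T$ trims the boundary with velocity $u=\pi/2T$. Let $I=-\oint\dot q_2\,\dd z$, computed before rescaling. Then $I=TH'+2H$, and Lemma~\ref{lem:stokes} gives $\|\dot L\chi\|^2=\pi I/2T$. Move the contour to distance $\pi/4$ from the boundary. It has length $O(T)$, so \eqref{eq:coeff} and the Cauchy--Schwarz inequality give
\[I\le C\Lambda T^{1/2}\|\dot L\chi\|\le C\Lambda I^{1/2}.\]
Thus $0\le I\le C\Lambda^2$, and the claim follows since $|H|\le C\Lambda^2$.

\emph{Step 2: $\Lambda^2\le C\max(1,\sum h_a)$.} Suppose that this fails along a sequence. After passing to a subsequence, the $q_k/\Lambda^k$ converge to sections $v_k$ of $\omega^k$ on the double of $\Sg_\infty$, not all zero. Apply Corollary~\ref{cor:roots} on a small disc about a boundary point, with the coefficients of $L$ frozen at that point. Let first $\Lambda\to\infty$, and then let the radius tend to zero. We find that $w^N+\sum v_kw^{N-k}$ has only real roots along the boundary.

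In particular $v_2\le0$ there, so each $h_a/\Lambda^2$ has a nonnegative limit. By our assumption all these limits are zero. On each thrice-punctured sphere, $v_2$ is then a quadratic differential with at most simple poles, so $v_2=0$. The roots are real and the sum of their squares is $-2v_2$. Hence all $v_k$ vanish, which is a contradiction.

\emph{Step 3: $\Lambda$ is bounded.} The first two steps give $\Lambda^2\le C\max(1,H)$, and then $\Lambda\le T^C$ by Gronwall's inequality. Fix a neck and put $P(w)=w^N+\sum\langle q_k\rangle w^{N-k}$. On the middle circle, the coefficients of $L-P(\partial)$ are at most $\epsilon=T^Ce^{-T/2}$. The monodromy around the neck is scalar, so all solutions have Fourier expansions in $e^{\nu z}$, with $\nu$ in a fixed coset of $\Z$.

At least $N$ of these frequencies satisfy $|P(\nu)|\le C\epsilon(1+|\nu|)^{N-2}$. Otherwise some nonzero solution would contain none of them, which contradicts Parseval's identity. These frequencies are $O(\Lambda)$, so $P(\nu)=o(1)$ for each of them. Hence the roots of $P$ lie within $o(1)$ of $N$ distinct points of the coset. The roots are continuous in $T$, so they converge. Thus $h_a$ is bounded, and so is $\Lambda$ by Step 2.

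A subsequential limit has distinct exponents with integer differences at each node. In the normal form of Section~\ref{sec:local}, the $r_{ij}$ vanish along the sequence, and hence in the limit. So the limit is real.
\end{proof}

\subsection{Shrinking holes}

Let $Y$ be a stable surface with punctures, possibly with boundary and marked points. Let $\Sg_T$ be obtained by removing the discs $|x|<e^{-T}$ about the punctures.

\begin{lem}\label{lem:shrink}
As $T\to\infty$, every open sheet converges to a real oper on $Y$.
\end{lem}

\begin{proof}
On each neck we write $x=e^{-T-iz}$ with $0\le\Im z\le T$, and call $\delta=T-\Im z$ the \emph{depth}. The hyperbolic density of $\Sg_T$ is at least $c/\min(\Im z,1+\delta)$, by reflection and by comparison with $Y$. Let $P(w)=w^N+\sum\langle q_k\rangle w^{N-k}$, a real polynomial for each neck. Let $R$ be the largest modulus of the roots $\ell_j$ of these polynomials, and put
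\[h=-\sum_{\text{necks}}\langle q_2\rangle=\tfrac12\sum\ell_j^2 .\]
Dots and primes denote derivatives in $T$ at fixed points of $Y$. We have $\dot L=\sum\dot c_mD_m+E$, where the $k$-th coefficient of $E$ is $O(\Lambda^ke^{-T})$. Lemma~\ref{lem:stokes} with $u=-1$, together with \eqref{eq:coeff} and \eqref{eq:triangular}, gives
\begin{equation}\label{eq:flow}
\|\dot L\chi\|^2=-2\pi h',\qquad
|\dot c_m|\le C\Lambda^{k(m)-1}\big(\|\dot L\chi\|_{L^2(B)}+\Lambda e^{-T}\big),
\end{equation}
where $B$ is a fixed disc in $Y$. Our aim is to show that $\|\dot L\chi\|_{L^2(B)}$ is integrable in $T$.

\emph{Step 1: a first bound.} On $|z|<T/2$ we have $|q_k-\langle q_k\rangle|\le C\Lambda^ke^{-T/2}$. Let
\[M(T)=1+\max_{T'\le T}\Lambda(T')e^{-T'/4N}.\]
Corollary~\ref{cor:roots}, with $R+M$ in place of $R$ and $\epsilon=Ce^{-T/4}$, gives $|\Im\ell_j|\le C(R+M)/T$. Therefore
\[R^2\le4h+CM^2/T^2 .\]
In particular $h\ge-CM^2$. Integrating \eqref{eq:flow} and using the Cauchy--Schwarz inequality gives $\Lambda\le CT^{1/2}M$. It follows that $M$ is bounded. Since $h$ decreases, we obtain
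\begin{equation}\label{eq:first}
\Lambda\le CT^{1/2},\qquad R^2\le4h+CT^{-2}\le C .
\end{equation}

\emph{Step 2: the variation of $P$.} Put $R_1=R+1/T$. Apply \eqref{eq:coeff} on discs of radius $T/4$ centered at depth $T/2$ in the universal cover. On them $|q_k|\le CR_1^k$, and the mean of $|\dot L\chi|^2$ is at most $C|h'|/T$. So $|\langle\dot q_k\rangle|\le CR_1^{k-1}(|h'|/T)^{1/2}$. The case $k=2$ gives $|h'|\le CR_1^2/T$, and hence
\begin{equation}\label{eq:Pdot}
|\dot P|\le CR_1^2/T .
\end{equation}

\emph{Step 3: test operators.} Split $\Sg_T$ into the \emph{deep part}, where $\delta\ge C_0\log T$, and its complement $S$. Here $C_0$ is a large constant depending on $N$. Where $\delta\ge\frac12C_0\log T$ we have $|q_k|\le CR_1^k$. By \eqref{eq:elliptic}, the derivatives of $\chi$ up to order $N$ have $L^2$ norm at most $T^{C(N)}$ on the deep part. (For $\Im z\le1$ they are bounded directly by the differential equation.) So on the deep part we may replace $L$ by $P(\partial)$ and $\dot L$ by $\dot P(\partial)$, at the cost of errors $O(T^{-10})$ in all the norms and pairings below.

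For a holomorphic one-form $\dd f$, the operator $\sum_{j\ge1}f^{(j)}L_j$ does not depend on the coordinate. Hence a section $(a_1,\dots,a_N)$ of the bundle of $(N-1)$-jets of $\omega$ defines an operator $\sum a_jL_j$. We take $a_1=0$, and work on the double of $Y$, or on the compactification of $Y$ if it has no boundary. The bundle of such jets is filtered by the $\omega^j$ with $j\ge2$. Their first cohomology still vanishes when we require vanishing at all marked points and punctures. So there are sections that vanish at the marked points and take any prescribed values at the punctures.

The polynomials $P^{(j)}$ with $j\ge2$ form a basis of the polynomials of degree at most $N-2$. Given such a polynomial $Q$ for each neck, we thus obtain an operator $D_Q=\sum_{j\ge2}a_jL_j$, with $|a_j|\le C|Q|$, that equals $Q(\partial)+O(|Q|T^Ne^{-\delta})$ on the necks. The $a_j$ decay exponentially in the strips at the marked points. Applying \eqref{eq:Lj} on discs of radius $O(\log T)$, we get
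\begin{equation}\label{eq:shallow}
\|D_Q\chi\|_{L^2(S)}\le C|Q|(\log T)^N .
\end{equation}

\emph{Step 4: $h$ decays.} Take $Q=NP-wP'(w)$, whose coefficient of $w^{N-2}$ is $2\langle q_2\rangle$. By Lemma~\ref{lem:stokes}, $\langle D_Q\chi,\dot L\chi\rangle=-4\pi h+O(T^{-10})$. On the deep part $D_Q\chi$ equals $-\partial L_1\chi$ up to a negligible error. By \eqref{eq:elliptic}, its mean square is $O(R_1^2+r^{-2})$ on discs of radius $r$ comparable to $\min(\Im z,\delta)$, and it is bounded for $\Im z\le1$. Together with \eqref{eq:shallow} this gives
\[\|D_Q\chi\|^2\le C\big(TR^2+(\log T)^{2N}\big).\]
Whenever $h\ge T^{-1/2}$, the right side is at most $CTh$ by \eqref{eq:first}. The Cauchy--Schwarz inequality then gives $-h'\ge ch/T$, where we may take $0<c\le1/2$. So $T^ch$ decreases whenever it exceeds $1$. Hence $h\le CT^{-c}$, and $R_1^2\le CT^{-c}$.

\emph{Step 5: conclusion.} Take $Q=\dot P$. Lemma~\ref{lem:stokes} gives $\langle D_Q\chi,\dot L\chi\rangle=\|\dot L\chi\|^2+O(T^{-10})$. The deep part contributes the same amount to both sides, up to $O(T^{-10})$. So by \eqref{eq:shallow} and \eqref{eq:Pdot},
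\[\|\dot L\chi\|_{L^2(S)}\le C|\dot P|(\log T)^N+CT^{-5}\le C(\log T)^N\,T^{-1-c}.\]
This is integrable. By \eqref{eq:flow}, $\Lambda$ is bounded and the $c_m$ converge. The limit has vanishing exponents at the punctures because $R\to0$. It is real, by continuity if $Y$ has boundary and by Lemma~\ref{lem:rigid} otherwise.
\end{proof}

\subsection{Extension of the sheets}

\begin{proof}[Proof of Theorem~\ref{thm:sheets}]
Each element of $\RO(\Sg')\times(\Pp)^s$ gives a local family by Proposition~\ref{prop:local}. This family lies in one open sheet, which we call \emph{regular} at $\Sg'$. Different elements give different open sheets. The set where an open sheet is regular is open, and the sheet extends continuously to that set. We must show that every open sheet is regular everywhere.

Consider first a stratum without punctures. Suppose that an open sheet is regular at a point of its closure, and hence at some point of the stratum. Its value there extends over the whole stratum, by Lemma~\ref{lem:paths} applied to the components. The open sheet attached to the extended oper is locally constant along the stratum. So our sheet is regular on the whole stratum.

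If $\Sg$ has no marked points, Lemma~\ref{lem:pinch} and local uniqueness show that every open sheet is regular at every triangulation. It is therefore regular on all strata without punctures.

If $\Sg$ has marked points, join it at these points to a fixed mirror image of itself. On the mirror image put the reflection of a transposed oper of the sheet, which is real and has the dual weights. We obtain a family of real opers on a stratum of a surface without marked points. By the previous case this family extends continuously when further arcs are pinched. So our open sheet is again regular on all strata without punctures.

Finally, let $\Sg'$ have punctures. Opening them gives a path in a stratum without punctures. By Lemma~\ref{lem:shrink}, applied to each component, the sheet converges along this path to a real oper. Its indices are eventually constant, so it is regular at $\Sg'$ by Proposition~\ref{prop:local}.
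\end{proof}

\section{Exponents and hives}\label{sec:hives}

We now prove Theorem~\ref{thm:bordered}. The surfaces in $\Tb$ on which a given arc is pinched form a connected set. So a sheet has a well-defined \emph{weight} on each oriented arc, read from its exponents at the node. By Theorem~\ref{thm:sheets}, cutting along arcs identifies the sheets of $\Sg$ with tuples of sheets of the pieces that have matching weights. Successive cuts are compatible, by continuity. Laminations have the same cutting property, and we compare the two structures on polygons.

On a disc with marked points of weights $\lambda^1,\dots,\lambda^n$, a real oper is the same as a real $N$-dimensional space of polynomials, without base points, that has vanishing orders $\lambda^i_k-\lambda^i_N+N-k$ at the $i$-th point and no other ramification. By \cite{MTV}, an intersection of Schubert varieties for osculating flags at distinct real points is transverse and consists of real points. Thus a triangle carries as many sheets as hives with the same side weights.

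In particular, a triangle with $\gamma_{23}=\square$ carries exactly one sheet and one hive if $\gamma_{13}-\gamma_{12}$ is one of the $\vare_i$, and none otherwise.

\begin{lem}\label{lem:swap}
Consider a sheet or a lamination on a quadrilateral with $\gamma_{12}=\gamma_{34}=\square$, $\gamma_{23}=\alpha$ and $\gamma_{14}=\alpha+\vare_i+\vare_j$. If $i\ne j$ and both $\alpha+\vare_i$ and $\alpha+\vare_j$ are dominant, then the diagonals $\gamma_{13}$ and $\gamma_{24}$ carry these two weights in some order. Otherwise they carry the only possible weight.
\end{lem}

\begin{proof}
Only the first case needs proof. There are then two sheets and two laminations.

For sheets, place the sides $12$, $23$, $34$, $41$ at $-b<0$, $0$, $a>0$, $\infty$. Let $m_k$ be the vanishing orders given by $\alpha$. Consider the span of
\[z^{m_i}(z-u),\qquad z^{m_j}(z-v),\qquad z^{m_k}\quad(k\ne i,j).\]
Its Wronskian is a monomial times $Az^2-(Bu+Cv)z+Duv$, where $A,B,C,D$ are Vandermonde determinants of the same sign, which we take to be positive. The Wronskian vanishes at $a$ and $-b$ exactly when
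\[Duv=-Aab,\qquad Bu+Cv=A(a-b).\]
There are two solutions, and in each of them $u$ and $v$ have opposite signs. The positive one tends to zero as $a\to0$, and the negative one tends to zero as $b\to0$. So the two collisions raise different vanishing orders at $0$.

For laminations, \eqref{eq:oct} gives $f_{13}+f_{24}\ge f_{14}+f_{23}$. Summing over all $v$ with $v_3+v_4=k-1$ yields
\[|\gamma_{13}|_k+|\gamma_{24}|_k\ge|\gamma_{14}|_k+|\gamma_{23}|_k .\]
If $i<j$, the case $k=i$ excludes $\gamma_{13}=\gamma_{24}=\alpha+\vare_j$. The flip is a bijection between two sets with two elements, so it exchanges the two weights.
\end{proof}

\begin{prop}\label{prop:polygons}
For all polygons there are bijections $\Phi$ from sheets to laminations that preserve the weights of sides and diagonals and commute with rotations and with cutting.
\end{prop}

\begin{proof}
Call a sheet or lamination a \emph{cap} if all sides except possibly one have weight $\square$. Number the vertices $0,\dots,m$ so that the exceptional side is $0m$. Every triangle of the fan at $0$ has a side $\square$. So caps of either kind correspond to sequences of dominant weights $\square=\gamma_{01},\gamma_{02},\dots,\gamma_{0m}$ with steps among the $\vare_i$.

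Lemma~\ref{lem:swap} determines $\gamma_{i+1,j+1}$ from $\gamma_{ij}$, $\gamma_{i+1,j}$ and $\gamma_{i,j+1}$, by the same rule for both kinds. Hence on caps there is a unique bijection $\Phi$ that preserves the weights of all sides and diagonals. Every dominant weight occurs on the exceptional side of some cap.

Given a sheet on an arbitrary polygon, glue a cap to each side. All sides of the result have weight $\square$. Apply $\Phi$, and restrict to the original polygon.

The outcome does not depend on the cap glued to any one side. Indeed, the polygon together with all the other caps is itself a cap, and its image is determined by its own diagonal weights. So the outcome depends on no choices, and it commutes with rotations. With the caps fixed, we see that it is a bijection. It commutes with cutting along a diagonal, because each half, together with its caps, serves as a cap for the other half.
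\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bordered}]
Real opers on $\Sg$ correspond to sheets by Theorem~\ref{thm:sheets}. Cut a sheet along a triangulation and apply $\Phi$ to each triangle. This gives a bijection onto $\Lam(\Sg)$.

To compare two triangulations that differ by a flip, cut along their common arcs and apply Proposition~\ref{prop:polygons} to the quadrilateral. The two results differ by \eqref{eq:oct}. So the bijection does not depend on the triangulation, and it therefore commutes with the mapping class group. The statement on exponents holds because $\Phi$ preserves weights.
\end{proof}

By construction, the bijection also commutes with cutting along arcs and with pulling back to finite covers. From now on we identify sheets with laminations.

\section{Punctures and peripheral shifts}\label{sec:punctures}

It remains to decide when two sheets have the same limit as holes shrink. For a hole $p$, let $F_p\subset\Tb$ be the connected set of surfaces whose only puncture is $p$. By Proposition~\ref{prop:local}, the subset of $F_p$ on which two sheets agree is open, and it is also closed. We write $l\sim_pl'$ if the sheets $l$ and $l'$ agree on $F_p$.

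\begin{prop}\label{prop:shift}
Suppose that $\Sg$ has no marked points and at least two holes. Then $l\sim_pl'$ if and only if $l$ and $l'$ differ by a shift at $p$.
\end{prop}

We reduce this to an annulus. Let $\mathbb A_n$ be an annulus with a hole $p$ and $n\ge2$ marked points of weight $\square$ on the other boundary circle. Triangulate it by the arcs from $p$ to the $n$ segments. A lamination is then a closed path $(\gamma_{pj})_{j\in\Z/n}$ in $\Pp$ with steps among the $\vare_i$. We call its sequence of steps its \emph{word}.

Shifts translate the path, so two laminations differ by a shift exactly when they have the same word. Laminations exist only if $n=Nk$ for an integer $k$. In that case the words are the sequences in which each $\vare_i$ occurs $k$ times, and there are $n!/(k!)^N$ of them.

\begin{lem}\label{lem:annulus}
On $\mathbb A_n$, we have $l\sim_pl'$ if and only if $l$ and $l'$ have the same word.
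\end{lem}

\begin{proof}
Suppose that $l\sim_pl'$. The same is then true of their pull-backs to the $m$-fold cover $\mathbb A_{mn}$. For $1<j<mn$, the boundary-parallel arc from the segment $0$ to the segment $j$ can be pinched within $F_p$. So the two pull-backs have the same weights $\gamma_{0j}$.

We compare the path $(\gamma_{0j})_j$ with $(\gamma_{pj})_j$. Take the polygon with vertices $p,0,1,\dots,mn-1$, and glue a cap to its side $p0$. Number the vertices of the cap $p=-M,\dots,-1,0$, where $M$ does not depend on $m$. Fix $i<0$, and for $j\ge1$ write
\[\gamma_{ij}=\gamma_{i+1,j}+\vare_r,\qquad\gamma_{i,j+1}=\gamma_{ij}+\vare_s .\]
If $\gamma_{i+1,j}+\vare_s$ is dominant, Lemma~\ref{lem:swap} shows that the paths at $i$ and $i+1$ take the same step, and $r$ is unchanged as $j$ increases by one. Otherwise $s=r+1$, and $r$ increases by one. So these two paths differ in at most $N-1$ steps.

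Hence the word of $(\gamma_{0j})_j$ differs from the periodic word of $l$ in at most $M(N-1)$ places. The same holds for $l'$, with its own $M$. Letting $m\to\infty$ shows that $l$ and $l'$ have the same word.

For the converse, it now suffices to show that there are at most $n!/(k!)^N$ classes for $\sim_p$. The classes correspond to the real opers on a punctured disc with marked points $x_1,\dots,x_n$ on the unit circle. Take finitely many of these opers. By Lemma~\ref{lem:ift}, we can deform them into distinct opers on the same surface, with a common polynomial $P_p$ that has distinct real roots $\ell_j$.

Each deformed oper lives on the sphere. In the coordinate $\log x$ it has a basis of solutions
\[x^{i\ell_j}f_j(x)\prod_{\nu=1}^n(x-x_\nu)^{-1/N},\qquad j=1,\dots,N,\]
with $f_j$ entire. The exponents at infinity are imaginary, so the $f_j$ are polynomials of degree at most $k$. The $\theta$-Wronskian of the functions $x^{i\ell_j}f_j$ is proportional to $\prod(x-x_\nu)$.

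This Wronskian is multilinear in the $f_j$, and it does not vanish identically when all $f_j$ are nonzero. It therefore defines a finite morphism $(\C\PP^k)^N\to\C\PP^n$ of degree $n!/(k!)^N$. Our opers give distinct points of one fiber.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shift}]
Choose an arc with both ends on another hole that cuts off an annulus around $p$. Evaluate the sheets at a point of $F_p$ where this arc is pinched. We see that $l\sim_pl'$ if and only if they agree outside the annulus and their restrictions to the annulus are equivalent under $\sim_p$. The relation of differing by a shift at $p$ has the same description.

Both relations force the weights on the arc to be equal. Glue one and the same cap to the marked point of the annulus, for both $l$ and $l'$. This changes neither relation and produces $\mathbb A_n$, so Lemma~\ref{lem:annulus} applies.
\end{proof}

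\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Sg$ be obtained by opening all $s$ punctures of $X$, so that $\T(X)$ is a stratum of $\Tb(\Sg)$. By Theorems~\ref{thm:sheets} and~\ref{thm:bordered},
\[\Lam(\Sg)\cong\RO(X)\times(\Pp)^s .\]
Write $l\sim l'$ if two sheets have the same value at $X$. If $l\sim_pl'$, then $l\sim l'$ by continuity. Conversely, if $l\sim l'$ and their indices differ only at $p$, then $l\sim_pl'$ by Proposition~\ref{prop:local}. So $\sim$ is generated by the relations $\sim_p$, and it does not depend on the point $X\in\T(X)$.

If $s\ge2$, Proposition~\ref{prop:shift} shows that $l\sim l'$ if and only if the laminations differ by shifts at the holes.

If $s=1$, the genus is positive, and we pass to a connected double cover. It has two holes, which are exchanged by the deck transformation. We have $l\sim l'$ exactly when the pull-backs are equivalent, that is, when the pull-backs differ by shifts. By symmetry the two shifts are equal. So again $l\sim l'$ if and only if $l$ and $l'$ differ by a shift.

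Thus $\RO(X)$ is identified with the set of laminations modulo shifts, which is $\Lam_0(X)$. This identification commutes with the mapping class group by Theorem~\ref{thm:bordered}. The sheets are continuous on $\T(X)$, and by Proposition~\ref{prop:local} a real oper close to a sheet over $\T(X)$ lies on it. Hence the identification is a homeomorphism from the space of real opers onto $\T(X)\times\Lam_0(X)$.
\end{proof}

\end{document}
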